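# Linkage classes, Euler classes and Nori's homotopy question

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a projective module of rank $n$ over an arbitrary noetherian ring of dimension $d$. For $2n\ge d+2$ we show that the homotopy obstruction monoid of Mandal and Mishra is a group. It is a quotient of a group of even linkage classes. For $2n\ge d+3$, the Euler class of $P$ in the linkage group vanishes if and only if $P$ has a free summand of rank one. Over unramified regular rings the two groups agree, and Nori's homotopy question has a positive answer. We also remove the hypothesis $\mathbb Q\subset A$ from the splitting theorem of Bhatwadekar and Sridharan.

## 1. Introduction

Rings are commutative and noetherian. Let $A$ have dimension $d$, and let $P$ be a finitely generated projective $A$-module of constant rank $n\ge2$.

A *cycle*, or local orientation, is a pair $x=(I,\omega)$ consisting of an ideal $I$ and a surjection $\omega:P\to I/I^2$. Each $f\in P^*$ defines a cycle $Z(f)$ with ideal $f(P)$. Such cycles are called *global*. Two cycles are *disjoint* if their ideals are comaximal. They then have a sum $x+y$, given by the Chinese remainder theorem. The empty cycle $(A,0)$ is denoted by $0$.

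Let $\pi_0(P)$ be the set of cycles modulo the equivalence relation generated by identifying $H(0)$ with $H(1)$, for cycles $H$ of $P[T]$. This is the set $\pi_0(\mathcal{LO}(P))$ of [MM1].

### Known results

**Group structure.** Mandal and Mishra [MM1, Theorem 6.5] proved that $\pi_0(P)$ is an abelian monoid if $2n\ge d+2$ and $A$ is regular and contains a field of characteristic $\ne2$. They showed that it is a group if $P$ has a free summand, and later also if $n=d$ under regularity hypotheses [MM2]. Both papers leave the general case open.

For $P$ free, $A$ smooth over a field and $2n\ge d+2$, Asok and Fasel identified $\pi_0(P)$ with a motivic cohomotopy group. When the field is infinite, they also identified it with the Euler class group $E^n(A)$. See [AF], with its appendix by Das, and [As] for characteristic $2$.

**Lifting and splitting.** Suppose $2n\ge d+3$. Bhatwadekar and Keshari [BK], extending [BS1], answered Nori's homotopy question [Ma] for $A$ essentially smooth over an infinite perfect field. For such $A$, with $1/2\in A$, Mandal and Mishra deduced that $\pi_0(P)$ detects global cycles of height $\ge n$ and free summands of $P$ [MM1, Theorem 4.3 and Corollary 4.6]. Nori's question can fail for singular rings and for $2n=d+2$ [BS1, Examples 6.4 and 3.15]. For recent work on singular affine algebras, see [BD] and [J].

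**Top rank.** For $n=d$ and $\mathbb Q\subset A$, Bhatwadekar and Sridharan [BS2] defined an Euler class in $E^d(A,\det P)$ and proved that it detects free summands. Das [D, §3] showed, for trivial determinant, that it suffices that $(d-1)!$ be invertible or that all projective $A[T]$-modules be extended. He asked whether the class is well defined over every noetherian ring. Schlichting [Sc] has a different complete obstruction, for oriented modules of top rank over rings with infinite residue fields.

### New results

Call two cycles *linked* if they are disjoint and their sum is global. Write $x\sim y$ if $x$ and $y$ are joined by an even number of links, and let $\operatorname{Lk}(P)$ be the set of classes $[x]$. Every global cycle is linked to $0$. Hence
$$e(P):=[Z(f)]\in\operatorname{Lk}(P)$$
does not depend on $f\in P^*$.

**Theorem A.** *Let $A$ be any noetherian ring, and let $2n\ge d+2$.*

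1. *The sum of disjoint cycles of height $\ge n$ makes $\operatorname{Lk}(P)$ and $\pi_0(P)$ into abelian groups. The second is a quotient of the first.*
2. *$\operatorname{Lk}(P)$ is the free abelian group on the connected cycles of height $n$, modulo the differences $Z(f)-Z(g)$ of global cycles of height $\ge n$.*

**Theorem B.** *Let $A$ be any noetherian ring, and let $2n\ge d+3$. A cycle $(I,\omega)$ with $\dim A/I\le n-2$ is global if and only if its class in $\operatorname{Lk}(P)$ is $e(P)$. In particular,*
$$P\cong P'\oplus A\ \text{ for some }P'\iff e(P)=0.$$

Say that $A$ satisfies **(R)** if each local ring $A_{\mathfrak m}$ is a filtered colimit of smooth algebras over a perfect field, or over a discrete valuation ring with perfect residue field. By Popescu's theorem this includes all regular rings containing a field and all unramified regular rings. It also includes smooth algebras over rings of integers of number fields.

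**Theorem C.** *Suppose $A$ satisfies* (R).

1. *For every $n\ge2$, the natural maps $\operatorname{Lk}(P)\to\operatorname{Lk}(P[T])$ and $\operatorname{Lk}(P)\to\pi_0(P)$ are bijective. Thus Theorem B holds with $\pi_0(P)$ in place of $\operatorname{Lk}(P)$.*
2. *(Nori's question.) Let $2n\ge d+3$, and let $(J,\omega)$ be a cycle of $P[T]$ with $\operatorname{ht}J\ge n$. Every surjection $P\to J(0)$ inducing $\omega(0)$ is the value at $T=0$ of a surjection $P[T]\to J$ inducing $\omega$. Moreover, every surjection $P[T]\to J/TJ^2$ lifts to a surjection $P[T]\to J$.*

**Theorem D.** *Let $A$ be any noetherian ring, let $n=d\ge3$, and fix $\chi:L\cong\Lambda^dP$. The Bhatwadekar–Sridharan class $e(P,\chi)\in E^d(A,L)$ is well defined. It vanishes if and only if $P$ has a free summand of rank one.*

Theorem A solves the open problem of [MM1, MM2] and removes their hypotheses on the ring. To my knowledge, Theorem B is the first Euler class criterion valid in this whole range over all noetherian rings. Theorem C removes the finite type, ground field and characteristic hypotheses of [BK] and [MM1]. It does not cover all ramified regular rings. Theorem D answers the question of Das.

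### Sources of the methods

The general position argument is due to Eisenbud–Evans [EE] and Plumstead [Pl]. Localization at $1+\mathfrak a$ and the addition and subtraction principles come from [BS1, BS2, BK]. The substitution $T\mapsto t^NT$ is Quillen's. We apply it directly to a section, which avoids any need to know that projective modules are extended. Section 6 uses the orthogonal group of a quadric, following Fasel and [AF, MM1], together with four theorems stated there.

## 2. Cycles and general position

In Sections 2–5, $R$ is any noetherian ring and $P$ is projective of rank $n\ge2$ over $R$. We often suppress base change from the notation.

Write $x=(I_x,\omega_x)$ and $|x|=V(I_x)$. Cycles pull back along ring maps, compatibly with sums and with $Z$. So links pull back to links. We write $x[T]$ for the pullback to $R[T]$. An automorphism $\tau$ of $P^*$ acts on orientations, and $Z(\tau f)=\tau Z(f)$. The cycle $\tau x$ depends only on $\tau$ modulo $I_x$.

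An element $f\in P^*$ *lifts* $x$ if $f(P)\subset I_x$ and $f$ induces $\omega_x$. The lifts form a coset of $I_x^2P^*$. Given a lift $f$, Nakayama's lemma gives $s\in I_x$ with $(1-s)I_x\subset f(P)$. Then $I_x=f(P)+Rs$, and
$$Z(f)=x+y$$
for a unique cycle $y$ disjoint from $x$. We call $y$ the *residual*. Its ideal is $f(P)+R(1-s)$, and $|y|$ is the set of zeros of $f$ outside $|x|$.

For a constructible set $S\subset\operatorname{Spec}R$, let $\delta(S)$ be the least $m$ such that $S$ is a finite union of locally closed sets of dimension $\le m$. Put $\delta(\emptyset)=-\infty$ and $\delta(R)=\delta(\operatorname{Spec}R)\le\dim R$. Upper bounds on $\delta$ pass to finite unions, constructible subsets and localizations. Also $\delta(S\times\mathbb A^1)\le\delta(S)+1$.

Call $S$ *small* if $\delta(S)\le n-2$. A cycle $x$ is *small* if $|x|$ is small. It is *generic* if $\operatorname{ht}I_x\ge n$ and $\delta(|x|)\le\delta(R)-n$. The empty cycle is both.

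**Lemma 2.1.** *Let $S_1,\dots,S_k$ be locally closed sets with union $S$. Let $N\subset M$ be finitely generated modules such that $N_{\mathfrak p}=M_{\mathfrak p}$ is free of rank $r$ for all $\mathfrak p\in S$. Then every coset $m+N$ contains an element whose zero set in each $S_i$ has codimension $\ge r$ in $S_i$.*

In particular, the zero set in $S$ can be made to have $\delta\le\delta(S)-r$. It is then empty if $\delta(S)<r$.

*Proof.* For $\mathfrak p\in S_i$ put $w_i(\mathfrak p)=r-\operatorname{codim}(\mathfrak p,S_i)$. Consider lists $m_0,\dots,m_l$ with $m_0\in m+N$ and $m_1,\dots,m_l\in N$. Let $\rho(\mathfrak p)$ be the dimension of their span in $M\otimes\kappa(\mathfrak p)$. Call the list *good* if
$$\rho(\mathfrak p)\ge\min(l+1,w_i(\mathfrak p))\quad\text{for all $i$ and all }\mathfrak p\in S_i.$$
The element $m$ followed by generators of $N$ is a good list. A good list with $l=0$ proves the lemma. So it suffices to shorten a good list with $l\ge1$.

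Call $\mathfrak p$ *critical* if $\rho(\mathfrak p)=w_i(\mathfrak p)\le l$ for some $i$. Every proper generization of $\mathfrak p$ in $S_i$ then has larger $\rho$. Thus $\mathfrak p$ is a generic point of one of the closed subsets $\{\rho\le j\}$ of $S_i$, and there are finitely many critical primes. Order them so that none is contained in a later one, and treat them in turn.

Suppose that at the current prime $m_l$ is not in the span of $m_0,\dots,m_{l-1}$. These $l$ elements are then dependent there, so one of them is a combination of the others. Add $\lambda m_l$ to that one, where $\lambda$ lies in all earlier critical primes but not in the current one.

At the end, delete $m_l$. This leaves $\rho$ unchanged at critical primes and lowers it by at most one elsewhere. The shorter list is good. ∎

**Lemma 2.2.** *Let $W$ be closed with $\delta(W)\le n-1$. Every cycle is linked to a generic cycle disjoint from $W$. Every class in $\operatorname{Lk}(P)$ has a generic representative disjoint from $W$.*

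*Proof.* Apply Lemma 2.1 to the coset of lifts of $x$. For the $S_i$, take the complement of $|x|$ and its intersections with the pieces of decompositions realizing $\delta(R)$ and $\delta(W)$. The residual is as required. For the second assertion, do this twice. ∎

## 3. Two lemmas on transvections

For an ideal $\mathfrak b$, let $U(\mathfrak b)\subset\operatorname{Aut}(P^*)$ be the group generated by the elements
$$1+u\nu,\qquad u\in\mathfrak b,\quad \nu\in\operatorname{End}(P^*),\quad \nu^2=0.$$
If $I=f(P)$, then every element of $U(\mathfrak b)f$ has image $I$ and is congruent to $f$ modulo $\mathfrak bI$.

We will use the following **approximation principle**. Let $R'$ be a localization of $R$, and let $\mathfrak c$ be an ideal with $R/\mathfrak c=R'/\mathfrak cR'$. Then every element of $U(\mathfrak bR')$ is congruent modulo $\mathfrak c$ to an element of $U(\mathfrak b)$. Indeed, after clearing denominators each $\nu$ comes from a square-zero endomorphism over $R$. We then replace each $u$ by a congruent element of $\mathfrak b$.

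**Lemma 3.1.** *Let $I=f(P)$, and let $\mathfrak j$ be an ideal such that $\mathfrak jI$ lies in the Jacobson radical. Then $f+\mathfrak jI^2P^*\subset U(\mathfrak jI)f$.*

*Proof.* Fix a maximal ideal $\mathfrak m$. Clearing denominators in dual bases at $\mathfrak m$ gives $t\notin\mathfrak m$, $q_1,\dots,q_n\in P$ and $e_1,\dots,e_n\in P^*$ with
$$e_i(q_j)=t\delta_{ij},\qquad ty=\sum_i y(q_i)e_i\quad(y\in P^*).$$
As $\mathfrak m$ and $i$ vary, the modules $t^2\mathfrak jI^2e_i$ add up to $\mathfrak jI^2P^*$. So it suffices to show that $f+ue_1\in U(\mathfrak jI)f$ for every $f$ with image $I$ and every $u\in t^2\mathfrak jI^2$.

Put $f_i=f(q_i)$. Since $tI\subset(f_1,\dots,f_n)$, we can write
$$u=\lambda f_1(f_1-f_2)+\sum_{j\ge2}\mu_jf_j,\qquad \lambda\in\mathfrak j,\quad\mu_j\in\mathfrak jI.$$
Put $v=\lambda(f_1-f_2)\in\mathfrak jI$. Apply in turn the following elements of $U(\mathfrak jI)$:
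$$
\begin{aligned}
y&\mapsto y+\lambda f_1\,y(q_1-q_2)\,(e_1+e_2),\\
y&\mapsto y-v(1+tv)^{-1}y(q_1)\,e_2,\\
y&\mapsto y+\mu_j\,y(q_j)\,e_1\qquad(j\ge2).
\end{aligned}
$$
The first takes $f$ to $f+vf_1(e_1+e_2)$, whose value on $q_1$ is $(1+tv)f_1$. The second takes this to $f+vf_1e_1$. The remaining ones give $f+ue_1$. ∎

**Corollary 3.2.** *Let $I=f(P)$, $k\ge1$ and $g\equiv f\pmod{I^{k+1}}$. There is $a\in I^k$ with the following property. For every ideal $\mathfrak c$ modulo which $1-a$ is a unit, some element of $U(I^k)f$ is congruent to $g$ modulo $\mathfrak c$.*

*Proof.* Apply Lemma 3.1 over $R_{1+I^k}$ with $\mathfrak j=I^{k-1}$. The resulting identity $g=\tau f$ holds over $R_{1-a}$ for some $a\in I^k$, with $\tau\in U(I^kR_{1-a})$. Now approximate $\tau$. ∎

**Lemma 3.3.** *Let $\mathfrak a$ lie in the Jacobson radical. Suppose $f(P)=g(P)=I$ and $g\equiv f\pmod{I^{k+1}}$, where $k\ge1$. If $V(\mathfrak a)\setminus V(I)$ is small, then $g\in U(I^k)f$.*

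*Proof.* Write $U=U(I^k)$. For $h,\phi\in P^*$, let $\mathfrak d(h,\phi)$ be the ideal generated by the elements $h(p)\phi(q)-h(q)\phi(p)$. It cuts out the locus where $h$ and $\phi$ are dependent. Each $u\in\mathfrak d(h,\phi)$ equals $h(r)$ for some $r\in P$ with $\phi(r)=0$. The map $y\mapsto y(r)\phi$ has square zero, so
$$h+au\phi\in Uh\qquad\text{for }a\in I^k,\ u\in\mathfrak d(h,\phi).\tag{1}$$

By Corollary 3.2 there is $a\in I^k$ such that, for every $M$, some element of $Ug$ is congruent to $f$ modulo $a^M$. Put
$$\mathfrak k=\mathfrak aI^{k+1},\qquad S=V(\mathfrak k)\cap D(a).$$
The set $S$ is small, and $P^*/Rf$ is locally free of rank $n-1$ along it. By Lemma 2.1 there is $\phi$ independent of $f$ at every point of $S$. Hence some $u\in\mathfrak d(f,\phi)$ satisfies $u\equiv a^N\pmod{\mathfrak k}$ for some $N$. Put $h=f-au\phi$. Then $h\in Uf$ by (1).

Let $M=2N+2$. Moving $g$ in its orbit, we may assume $g\equiv f\pmod{a^M}$.

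We may also assume that $g$ and $h$ are independent on $S$. To see this, choose $q\in P$ with $h(q)=a$. For $\psi\in P^*$, the map $\nu(y)=y(q)(a\psi-\psi(q)h)$ has square zero. Replacing $g$ by $(1+a^M\nu)g$ adds $a^{M+1}g(q)\psi$ to its class in $P^*/Rh$. By Lemma 2.1 we can choose $\psi$ so that the new class has no zero on $S\cap D(g(q))$. On $S\cap V(g(q))$ the class is unchanged. It is nonzero there, because $g\ne0$, $g(q)=0$ and $h(q)\ne0$ at such points.

Now write $g=f+a^M\xi$ and put $\phi'=\phi+a^{N+1}\xi$. Then
$$g\equiv h+a^{N+1}\phi'\pmod{\mathfrak k}.$$
So $h$ and $\phi'$ are independent on $S$. Therefore $a$ is nilpotent modulo $\mathfrak d'=\mathfrak d(h,\phi')+\mathfrak k$. Since $\mathfrak d(h,\phi)=\mathfrak d(f,\phi)$, we also have $a^N\in\mathfrak d'+(a^{N+1})$. Together these give $a^N\in\mathfrak d'$.

By (1), some element of $Uh$ is therefore congruent to $g$ modulo $\mathfrak k$. Lemma 3.1, with $\mathfrak j=\mathfrak aI^{k-1}$, finishes the proof. ∎

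## 4. The group structure

**Lemma 4.1 (replacement).** *Let $x$ and $y$ both be linked to $c$. Let $z$ be a small cycle disjoint from $x$, $y$ and $c$. Let $W$ be closed with $\delta(W)\le n-1$. Then $x+z$ and $y+z$ are linked to a common generic cycle $c'$ disjoint from $W$.*

*Proof.* Write $Z(f)=x+c$ and $Z(g)=y+c$. Put $\mathfrak a=I_cI_z$. Over $R_{1+\mathfrak a}$ we have $Z(f)=Z(g)=c$, so Lemma 3.3 applies with $k=1$. Thus $g=\tau f$ over $R_t$, for some $t\in1+\mathfrak a$ and $\tau\in U(R_t)$. Since $\mathfrak a$ is comaximal with $I_xI_y$, we may take $t\in I_x^2I_y^2$.

Choose $N\ge1$ such that $t^{N-1}\tau$ comes from some $\rho\in\operatorname{End}(P^*)$. For $\phi\in P^*$ put
$$f'=f+t^N\phi,\qquad g'=g+t\rho\phi.$$
Then $g'=\tau f'$ on $D(t)$. The elements $f'$ and $g'$ lift $x$ and $y$, and their zero sets in $V(t)$ are $|x|$ and $|y|$.

As $t$ is a unit modulo $I_z^2$, we can choose $\phi$ so that $f'$ lifts $z$. We may still change $\phi$ by elements of $I_z^2P^*$. Apply Lemma 2.1 on $D(t)\setminus|z|$, as in Lemma 2.2. We get
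$$Z(f')=x+z+c',\qquad Z(g')=y+\tau(z+c'),$$
where $c'$ is generic, supported in $D(t)$, and disjoint from $W$.

Approximate $\tau$ modulo $I_zI_{c'}$ by some $\sigma\in U(tR)$. Then $Z(\sigma^{-1}g')=y+z+c'$. ∎

Take $z=0$ and replace one term of a chain at a time. This gives:

**Corollary 4.2.** *In any chain of links, the interior terms can be made generic and disjoint from $W$, without changing the length or the endpoints.*

### Proof of Theorem A

Here $R=A$. Since $d-n\le n-2$, cycles of height $\ge n$ are small.

*Addition.* If $x\sim x'$ and both are disjoint from a small cycle $z$, then
$$x+z\sim x'+z.\tag{2}$$
Indeed, Corollary 4.2 moves the chain off $|z|$, and Lemma 4.1 then applies to each consecutive pair of links.

By Lemma 2.2, any two classes have disjoint small representatives $x,y$. Define their sum to be $[x+y]$. If $x',y'$ is another choice, take a small $x''\sim x$ disjoint from $y$ and $y'$. By (2),
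$$x+y\sim x''+y\sim x''+y'\sim x'+y'.$$
So the sum is well defined. Choosing pairwise disjoint representatives shows that it is commutative and associative, with identity $[0]$. By (2), the formula $[x]+[z]=[x+z]$ holds for all disjoint $x,z$ with $z$ small.

*Inverses.* Let $z$ be small. By Lemma 2.2 there is a cycle $c$ linked to $0$ and disjoint from $z$. There is also a generic cycle $y$ linked to $c+z$. Both $y+z$ and $0$ are linked to $c$. Hence $[y]+[z]=0$.

*Homotopy.* Suppose $Z(f)=x+c$ and $Z(g)=y+c$. Then $(1-T)f+Tg$ lifts $c[T]$, and its residual $H$ has $H(0)=x$ and $H(1)=y$. Hence, for any $n$ and $d$, the set $\pi_0(P)$ is the quotient of $\operatorname{Lk}(P)$ by the equivalence relation generated by the pairs $([H(0)],[H(1)])$.

This set of pairs is invariant under translation. Indeed, let $H$ be a cycle over $A[T]$ and let $z$ be small. Since $\delta(|z[T]|)\le n-1$, Lemma 2.2 gives $H'\sim H$ disjoint from $z[T]$. The ends of $H'+z[T]$ have classes $[H(0)]+[z]$ and $[H(1)]+[z]$. So $\pi_0(P)$ is a quotient group of $\operatorname{Lk}(P)$.

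*Presentation.* Let $\mathcal E$ be the group presented in part 2, where a cycle stands for the sum of its connected components. There is an evident homomorphism $\mathcal E\to\operatorname{Lk}(P)$.

Conversely, send a class to any representative of height $\ge n$. By Corollary 4.2, two such representatives are joined by an even chain of cycles of height $\ge n$. Each pair of links $x+c=Z(f)$, $y+c=Z(g)$ gives $x=y$ in $\mathcal E$. So this map is well defined. It is additive and inverse to the first. ∎

The group $E(P)$ of [MM1] is therefore $\operatorname{Lk}(P)/\mathbb Ze(P)$.

**Remark 4.3.** If $\tau\in U(R_{1+I_x})$, then $\tau x\sim x$. Indeed, write $Z(f)=x+c$ and approximate $\tau$ modulo $I_x$ by $\sigma\in U(I_c)$. Then $Z(\sigma f)=\tau x+c$. So elementary changes of orientation do not affect classes. In particular, for $2n\ge d+2$, the group $\operatorname{Lk}(A^n)$ is the Euler class group $E^n(A)$.

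## 5. Lifting

**Proposition 5.1.** *Let $V(\mathfrak a)$ be small and put $B=R_{1+\mathfrak a}$. Let $H=(J,\omega)$ be a cycle over $R[T]$ that is supported over $V(\mathfrak a)$ and becomes global over $B[T]$. Suppose $Z(g)=H(0)+b$, where $b$ is disjoint from $V(\mathfrak a)$. Then there is $F\in P^*[T]$ with*
$$F(0)=g,\qquad Z(F)=H+b[T].$$
*Given $k\ge1$ and a lift $\Phi$ of $H$ with $\Phi(0)=g$, one can also arrange $F\equiv\Phi\pmod{J^{k+1}}$.*

*Proof.* Such a $\Phi$ always exists, since $J^2$ maps onto $J(0)^2$. Replacing $\mathfrak a$ by a power does not change $B$, so we may assume $\mathfrak a\subset J^{k+1}$.

Work first over $B[T]$, and choose $G$ with $Z(G)=H$. By Corollary 3.2, applied with exponent $1$ and $\mathfrak c=J^{k+1}$, we may assume $G\equiv\Phi\pmod{J^{k+1}}$. Lemma 3.3 over $B$ gives
$$g=\prod_i(1+u_i\nu_i)\,G(0),\qquad u_i\in J(0)^kB,\quad\nu_i^2=0.$$
Lift each $u_i$ to $J^kB[T]$ and apply the lifted product to $G$. We now have
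$$G(P[T])=J,\qquad G\equiv\Phi\pmod{J^{k+1}},\qquad G(0)=g.$$

These relations already hold over $R_t[T]$ for some $t\in1+\mathfrak a$, and we may take $t\in I_b^2$. For large $N$, the element $G(t^NT)$ is the image of some
$$F\in g+tT\,P^*[T].$$

Over $R_t[T]$, the image of $F$ contains $\mathfrak a$. This is because the image of $G$ does, and the substitution $T\mapsto t^NT$ fixes $\mathfrak a$. Also $F\equiv G\pmod{\mathfrak a}$, because $t^N\equiv1$. Hence, over $R_t[T]$, the image of $F$ is $J$ and $F\equiv\Phi\pmod{J^{k+1}}$. This congruence holds over $R[T]$, since $t$ is a unit modulo $J^{k+1}$.

Finally, $F\equiv g\pmod t$. So $F$ lifts $b[T]$, and its zero set in $V(t)$ is $|b[T]|$. Thus $Z(F)=H+b[T]$. ∎

**Corollary 5.2 (addition and subtraction).** *Suppose $\delta(R)\le2n-3$ and $P\cong P'\oplus R$. Let $a$ and $x$ be disjoint small cycles, with $a$ global. Then $x$ is global if and only if $a+x$ is global.*

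*Proof.* Write $a=Z(\beta,u)$ with $\beta\in P'^*$ and $u\in R$. Changing $\beta$ by an element of $u^2P'^*$ does not change $a$. By Lemma 2.1 we may therefore assume that the zero set of $\beta$ in $D(u)$ is small and misses $|x|$. Its zero set in $V(u)$ is $|a|$. So for $\mathfrak a=\beta(P')$, the set $V(\mathfrak a)$ is small and misses $|x|$.

The global cycle $H=Z(\beta,(1-T)u+T)$ is supported over $V(\mathfrak a)$. It has $H(0)=a$ and $H(1)=0$. Apply Proposition 5.1 with $b=x$ to $H(T)$ for one implication and to $H(1-T)$ for the other, and evaluate at $T=1$. ∎

**Lemma 5.3.** *Let $\dim R\le2n-3$, let $V(\mathfrak a)$ be small, and put $B=R_{1+\mathfrak a}$. Then $\delta(B[T])\le2n-3$, and every cycle over $B$ is global. In particular, $P\otimes B$ has a free summand of rank one.*

*Proof.* All maximal ideals of $B$ lie in $V(\mathfrak a)$. So the complement of $V(\mathfrak a)$ in $\operatorname{Spec}B$ has dimension $\le\dim R-1$. This gives $\delta(B[T])\le\max(n-1,\dim R)\le2n-3$. By Lemma 2.2, every cycle over $B$ is linked to one missing $V(\mathfrak a)$, and such a cycle is empty. ∎

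**Theorem 5.4.** *Assume one of the following:*

1. *$\delta(R)\le2n-3$ and $P\cong P'\oplus R$;*
2. *$\dim R\le2n-3$.*

*Then every small cycle of class $e(P)$ is global.*

*Proof.* Such a cycle is joined to $0$ by an odd number of links. By Corollary 4.2 we may take the interior terms generic, so that they have $\delta\le n-3$. The term next to $0$ is global. By induction along the chain, it suffices to prove the following claim.

> Let $c$ and $x$ be small cycles, both linked to a cycle $a$ with $\delta(|a|)\le n-3$. If $c$ is global, then so is $x$.

In case 1, apply Corollary 5.2 twice: first $a$ is global, and then $x$ is.

In case 2, write $Z(f)=a+c$ and $Z(h)=a+x$. Let $S\subset\operatorname{Spec}R[T]$ be the complement of $V(T(1-T)I_a)$. By Lemma 2.1, choose
$$F\in(1-T)f+Th+T(1-T)I_a^2P^*[T]$$
whose zero set $C$ in $S$ has codimension $\ge n$. Then $Z(F)=a[T]+H$, where
$$H(0)=c,\qquad H(1)=x,\qquad |H|=(|c|\times\{0\})\cup(|x|\times\{1\})\cup C.$$

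We have $\dim C\le\dim R+1-n\le n-2$, so $H$ is small. The primes in $C$ contract to primes of height $\ge n-1$ in $R$. Hence the closure of the image of $C$ in $\operatorname{Spec}R$ has dimension $\le n-2$. Therefore $H$ is supported over a small closed set $V(\mathfrak a)$.

Put $B=R_{1+\mathfrak a}$. By Lemma 5.3, Corollary 5.2 applies over $B[T]$, and the small cycle $a[T]$ is global there. As $a[T]+H$ is global, $H$ is global over $B[T]$. Since $H(0)=c$ is global over $R$, Proposition 5.1 with $b=0$ shows that $H$ is global over $R[T]$. So $x=H(1)$ is global. ∎

**Proof of Theorem B.** Global cycles have class $e(P)$, and the converse is case 2 of Theorem 5.4. The empty cycle is global exactly when there is a surjection $P\to A$. ∎

We also obtain the exact obstruction to Nori's question over an arbitrary noetherian ring.

**Theorem 5.5.** *Let $2n\ge d+3$, and let $H=(J,\omega)$ be a cycle over $A[T]$ with $\operatorname{ht}J\ge n$. Let $\Phi$ be a lift of $H$ with $\Phi(0)(P)=J(0)$. There is a surjection $F:P[T]\to J$ with $F\equiv\Phi\pmod{TJ^2}$ if and only if $[H]=e(P[T])$ in $\operatorname{Lk}(P[T])$.*

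*Proof.* Necessity is clear. Conversely, put $\mathfrak a=J\cap A$ and $B=A_{1+\mathfrak a}$. Both $V(J)$ and $V(\mathfrak a)$ have dimension at most $d+1-n\le n-2$. By Lemma 5.3 and case 1 of Theorem 5.4, $H$ is global over $B[T]$.

By the Artin–Rees lemma, $J^{k+1}\cap(T)\subset TJ^2$ for some $k\ge1$. Apply Proposition 5.1 with this $k$, with $g=\Phi(0)$ and with $b=0$. ∎

## 6. Homotopy and linkage over regular rings

For a noetherian $A$-algebra $R$, give $V=P_R^*\oplus P_R\oplus R^2$ the quadratic form $f(p)-ss'$, and put
$$Q(R)=\{(f,p,s,s')\in V:\ f(p)=ss',\ s+s'=1\}.$$
A point $v\in Q(R)$ defines two linked cycles $\eta(v)$ and $\eta'(v)$. Their ideals are $f(P)+Rs$ and $f(P)+Rs'$, and both are oriented by $f$. By Section 2, every cycle has the form $\eta(v)$.

Let $\mathbf G$ be the stabilizer of $(0,0,1,1)$ in $SO(V)$. It preserves $s+s'$, so it acts on $Q$. It is the special orthogonal group of the form $f(p)+s^2$. When $P$ is free, it is the split group $SO_{2n+1}$.

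The cocharacter that acts with weights $-1,1,0,0$ on $f,p,s,s'$ defines two opposite proper parabolic subgroups. Their unipotent radicals $\mathcal N^+$ and $\mathcal N^-$ consist of those $\gamma\in\mathbf G$ for which $\gamma-1$ raises, respectively lowers, weights. Let $\mathbf E(R)$ be the group generated by $\mathcal N^+(R)$ and $\mathcal N^-(R)$.

**Lemma 6.1.** *For $\gamma\in\mathbf E(R)$ and $v\in Q(R)$, we have $\eta(\gamma v)\sim\eta(v)$.*

*Proof.* First suppose that $v(X)\in Q(R[X])$ has constant coordinates $s,s'\in R$. Choose $a\in s^2R$ with $1-a\in s'^2R$. Then $\eta(v(a))=\eta(v(0))$ and $\eta'(v(a))=\eta'(v(1))$. So $\eta(v(0))$ and $\eta(v(1))$ are both linked to $\eta'(v(1))$, and
$$\eta(v(0))\sim\eta(v(1)).\tag{3}$$

Let $\Gamma\subset\mathbf G(R)$ be the subgroup of elements that preserve $[\eta(v)]$ for all $v$. An element of $\mathcal N^+(R)$ fixes $f$ and changes $s$ by an element of $f(P)$. Hence $\mathcal N^+(R)\subset\Gamma$.

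An element of $\mathcal N^-(R)$ fixes $p$ and changes $(s,s')$ by $(\phi(p),-\phi(p))$, for some $\phi\in P_R^*$. This defines a homomorphism $\mathcal N^-(R)\to P_R^*$. Preservation of the quadratic form shows that its kernel consists of the maps
$$x_\theta(f,p,s,s')=(f+\theta(p,\cdot),\,p,\,s,\,s'),$$
where $\theta$ is an alternating form on $P_R$. These lie in $\Gamma$, by (3) applied to $x_{X\theta}v$.

For $b\in P_R$ and $\phi\in P_R^*$, define $u_b^+\in\mathcal N^+(R)$ and $u_\phi^-\in\mathcal N^-(R)$ by
$$
\begin{aligned}
u_b^+(f,p,s,s')&=\bigl(f,\ p+(s'-s-f(b))b,\ s+f(b),\ s'-f(b)\bigr),\\
u_\phi^-(f,p,s,s')&=\bigl(f+(s'-s-\phi(p))\phi,\ p,\ s+\phi(p),\ s'-\phi(p)\bigr).
\end{aligned}
$$
One checks that $(u_b^+)^{-1}=u_{-b}^+$.

Since $n\ge2$, the forms $\phi=\theta(\cdot,b)$ generate $P_R^*$ additively. It remains to show that $u_\phi^-\in\Gamma$ for these $\phi$. Put
$$\kappa(X)=u_b^+\,x_{X\theta}\,u_{-b}^+.$$
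Then $\kappa(0)=1$ and $\kappa(1)\in\Gamma$. Since $\theta(b,b)=0$, the map $\kappa(X)$ changes $s$ to $s+X\phi(p)$, exactly as $u^-_{X\phi}$ does. So $u^-_{X\phi}\kappa(X)^{-1}$ fixes $s$ and $s'$. By (3), $u^-_\phi\kappa(1)^{-1}\in\Gamma$, and hence $u_\phi^-\in\Gamma$. ∎

We use the following results, which hold in all characteristics.

* **(a)** [As, Theorem 1] For $P$ free, the orbit map $SO_{2n+1}\to Q$ through $(0,0,0,1)$ is a Zariski locally trivial $SO_{2n}$-torsor.
* **(b)** [GL, Theorems 1.8 and 1.9] Let $S$ be a filtered colimit of smooth algebras over a field or a discrete valuation ring. Every Zariski locally trivial torsor over $S[T]$ under a split reductive group is extended from $S$.
* **(c)** [St, Theorem 1.5] Let $S$ be smooth over a field, or over a Dedekind domain with perfect residue fields. For $\mathbf G=SO_{2n+1}$ with $n\ge2$, one has $\mathbf G(S[T])=\mathbf G(S)\mathbf E(S[T])$. This equality passes to filtered colimits.
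* **(d)** [PS, Theorem 1 and Lemma 17] For $n\ge2$, the group $\mathbf E$ is the usual elementary subgroup when $P$ is free. For any $P$, suppose $\sigma\in\mathbf G(A[T])$ has $\sigma(0)=1$ and lies in $\mathbf E(A_{\mathfrak m}[T])$ for all maximal ideals $\mathfrak m$. Then $\sigma\in\mathbf E(A[T])$.

### Proof of Theorem C

Let $H=\eta(v(T))$ be any cycle over $A[T]$. We show that
$$H\sim H(0)[T].\tag{4}$$

Fix a maximal ideal $\mathfrak m$. By (a) and (b), the point $v(T)$ lifts to $\mathbf G(A_{\mathfrak m}[T])$ under the orbit map. Hence there are $t\notin\mathfrak m$ and $\sigma_t\in\mathbf G(A_t[T])$ with $v(T)=\sigma_t(T)v(0)$.

We patch these by Quillen's argument. The element $\sigma_t(X+Y)\sigma_t(X)^{-1}$ equals $1$ at $Y=0$ and carries $v(X)$ to $v(X+Y)$. Substituting $t^NY$ for $Y$ clears its denominators. For $N$ large enough, the finitely many equations it satisfies also hold over $A[X,Y]$. We obtain $\gamma_t\in\mathbf G(A[X,Y])$ with
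$$\gamma_t(X,0)=1,\qquad\gamma_t(X,Y)\,v(X)=v(X+t^NY).$$

Write $1=\sum_i c_it_i^{N_i}$, using finitely many of these elements $t$. Evaluate $\gamma_{t_i}$ at $X=\sum_{j<i}c_jt_j^{N_j}T$ and $Y=c_iT$, and compose the results. This gives $\sigma\in\mathbf G(A[T])$ with $\sigma(0)=1$ and $v(T)=\sigma(T)v(0)$.

By (c) and $\sigma(0)=1$, we have $\sigma\in\mathbf E(A_{\mathfrak m}[T])$ for every $\mathfrak m$. By (d), $\sigma\in\mathbf E(A[T])$. Lemma 6.1 now gives (4).

By (4), the split injection $\operatorname{Lk}(P)\to\operatorname{Lk}(P[T])$ is onto. Evaluating (4) at $T=1$ gives $H(1)\sim H(0)$, so $\operatorname{Lk}(P)\to\pi_0(P)$ is bijective. This proves part 1.

For part 2, let $H=(J,\omega)$ and $H(0)=Z(f)$. Then (4) gives $[H]=e(P[T])$. Apply Theorem 5.5 to a lift $\Phi$ of $H$ with $\Phi(0)=f$.

For the last assertion, lift the given surjection onto $J/TJ^2$ to a map $\Phi:P[T]\to J$. Then $\Phi$ lifts a cycle with ideal $J$, and $\Phi(0)(P)=J(0)$. The same argument applies. ∎

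**Corollary 6.2.** *If $A$ satisfies* (R) *and $2n\ge d+2$, then $E^n(A)\cong\pi_0(A^n)$.*

This follows from Remark 4.3 and Theorem C. It extends the comparison of [AF, As] to finite fields and to mixed characteristic.

## 7. Proof of Theorem D

Let $n=d\ge3$ and $P_0=L\oplus A^{d-1}$. We recall the definitions of [BS2]. The group $E^d(A,L)$ is generated by the connected cycles of $P_0$ of height $d$. Orientations that differ by $SL(P_0/IP_0)$ are identified, and global cycles are set equal to zero.

For a cycle $x=(I,\omega)$ of $P$ of height $\ge d$, choose an isomorphism $\gamma:P_0/IP_0\to P/IP$ of determinant $\chi$. Put $\chi^*x=(I,\omega\gamma)\in E^d(A,L)$. The class $e(P,\chi)$ is $\chi^*Z(f)$, for $f$ with $\operatorname{ht}f(P)\ge d$. We must show that it does not depend on $f$.

For an ideal $I$ of height $\ge d$, the ring $A/I$ is artinian and $A_{1+I}$ is semilocal. So $P_0$ is free over $A_{1+I}$, and every element of $SL(P_0/IP_0)$ lifts to a product of elementary matrices over that ring. By Remark 4.3, such a change of orientation preserves linkage classes. The same holds for $P$. Since $e(P_0)=0$, Theorem A gives
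$$E^d(A,L)=\operatorname{Lk}(P_0).$$

Let $f_0,f_1\in P^*$ have images of height $\ge d$. Apply Lemma 2.1 on $D(T(1-T))$ to the coset $(1-T)f_0+Tf_1+T(1-T)P^*[T]$. This gives $F$ with $F(0)=f_0$ and $F(1)=f_1$, whose image $J$ has height $\ge d$.

Put $\mathfrak a=J\cap A$ and $B=A_{1+\mathfrak a}$. Then $\dim A/\mathfrak a\le1\le d-2$, so $V(\mathfrak a)$ is small. The maximal spectrum of $B$ has dimension $\le1$. By Serre's splitting theorem there is an isomorphism $\gamma:P_0\otimes B\to P\otimes B$. After scaling a free summand, its determinant is $\chi$.

The elements of $1+\mathfrak a$ are units modulo $J$. So $H=(J,F\gamma)$ is a cycle of $P_0[T]$ over $A[T]$, and it is global over $B[T]$. By Lemma 2.2, $H(0)$ is linked to a cycle $b$ disjoint from $V(\mathfrak a)$. By Proposition 5.1, $H+b[T]$ is global. So $H(1)$ is also linked to $b$, and
$$\chi^*Z(f_0)=[H(0)]=[H(1)]=\chi^*Z(f_1).$$
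Thus $e(P,\chi)$ is well defined.

By the presentation in Theorem A, $\chi^*$ induces a homomorphism $\operatorname{Lk}(P)\to\operatorname{Lk}(P_0)$. The same argument with $P$ and $P_0$ interchanged gives its inverse. So we have an isomorphism
$$\operatorname{Lk}(P)\cong E^d(A,L),\qquad e(P)\mapsto e(P,\chi).$$
Since $2d\ge d+3$, Theorem B gives the splitting criterion. ∎
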